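# Fast rotation about any non-vanishing field prevents blow-up in the three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the forced three-dimensional Navier–Stokes equations on a torus with Coriolis force $\varepsilon^{-1}B(x)\times u$, where $B$ is an arbitrary smooth field without zeros. We prove global regularity for arbitrarily large data and forces when $\varepsilon$ is small. We also prove strong convergence, after filtering, to a well-posed resonant system. No symmetry, spectral or non-resonance hypothesis is needed. This extends the Babin–Mahalov–Nicolaenko theorem from constant to variable rotation.

## 1. Introduction

Let $\mathbb T$ be a flat three-dimensional torus and $B\in C^\infty(\mathbb T;\mathbb R^3)$. Let $A=-\operatorname{div}(\nu\nabla)$, where $\nu$ is a constant symmetric positive definite matrix. We study
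$$
\partial_tu+u\cdot\nabla u+Au+\varepsilon^{-1}B(x)\times u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1.1}
$$
A strong solution is one that belongs to $C_tH^1\cap L^2_tH^2$ locally in time.

### Results

**Theorem 1.** *Assume that $B$ has no zeros. For every $M$ there are $\varepsilon_0,C>0$, depending only on $M,B,\nu,\mathbb T$, with the following property. Suppose that $0<\varepsilon\le\varepsilon_0$, that $\operatorname{div}u_0=0$, that $f$ has zero spatial mean, and that*
$$
\|u_0\|_{H^1}\le M,\qquad \sup_{t\ge0}\int_t^{t+1}\|f\|_{L^2}^2\le M^2 .
$$
*Then (1.1) has a unique global strong solution, and $\sup_{t\ge0}\|u\|_{L^4((t,t+1)\times\mathbb T)}\le C$.*

In particular, smooth data and forces give globally smooth solutions.

To describe the limit, let $H$ be the space of divergence-free $L^2$ fields and $\mathbb P$ the projection onto $H$. Set
$$L=\mathbb P(B\times\cdot),\qquad U(s)=e^{-sL}.$$
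The operator $L$ is bounded and skew-adjoint on $H$, which we complexify in spectral arguments. Write $H=H_p\oplus H_c$ for its pure point and continuous subspaces. Let $\Pi_\lambda$ be the projection onto $\ker(L-i\lambda)$, and put
$$
V=\Big\{\varphi\in H_p:\ \|\varphi\|_V^2=\sum_\lambda\|\Pi_\lambda\varphi\|_{H^1}^2<\infty\Big\}.
$$
Let $V_0\subset V$ consist of the finite sums of $H^1$ eigenfunctions. With $\mathfrak M=\lim_{\sigma\to\infty}\sigma^{-1}\int_0^\sigma ds$, define for real fields in $V_0$
$$
\mathfrak a(\varphi,g)=\mathfrak M\langle AU(s)\varphi,U(s)g\rangle,\qquad
\mathfrak b(\varphi,\psi,g)=\mathfrak M\langle U(s)\varphi\cdot\nabla U(s)\psi,U(s)g\rangle .
$$

**Theorem 2.** *Fix $B,u_0,f$ as in Theorem 1. The forms $\mathfrak a,\mathfrak b$ extend continuously to $V$. There is a unique $v\in L^\infty_{loc}([0,\infty);H)\cap L^2_{loc}([0,\infty);V)$ such that*
$$
\langle v(t),g\rangle+\int_0^t\big(\mathfrak a(v,g)+\mathfrak b(v,v,g)\big)=\langle u_0,g\rangle+\int_0^t\langle f,\Pi_0g\rangle\qquad(g\in V_0). \tag{1.2}
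$$
*As $\varepsilon\to0$, the solutions of (1.1) satisfy $u-U(t/\varepsilon)v\to0$ in $L^2((0,T)\times\mathbb T)$ for every $T$.*

### Previous results

For **constant** $B$, global regularity under fast rotation is due to Babin, Mahalov and Nicolaenko [BMN] on tori, and to Chemin, Desjardins, Gallagher and Grenier on $\mathbb R^3$; see [CDGG]. The periodic proof and its refinements [KY, CS] count resonances between explicit Fourier modes.

For **variable** $B$, the best results I know for (1.1) are these.

* Gallagher and Saint-Raymond [GSR] proved *weak* convergence of Leray solutions for $B=b(x_1,x_2)e_3$, with $b$ non-vanishing and satisfying geometric conditions. They single out fields of variable direction, depending on all three variables, as the more physical problem.
* Majdoub and Paicu [MP] proved global existence for *small* data when $B$ is independent of $x_3$. They proved *local* existence, uniformly in $\varepsilon$, when $B$ depends on one space variable, and note that they cannot treat two variables. They allow time-dependent $B$ and zero vertical viscosity.

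Thus for general $B$, even a lifespan independent of $\varepsilon$ appears to have been unknown.

Our starting point is the work of Dalibard and Saint-Raymond [DSR]. In a linear thin-layer model, they showed that a variable Coriolis factor makes waves create small scales. They left the convective term aside, expecting its effect to be large for resonant waves and small for dispersive ones. Theorem 2 establishes such a dichotomy for (1.1): only eigenfunctions in $H^1$ survive, and they interact only through resonances.

The creation of small scales is a real obstacle. Take $\nu=I$, $B=b(x_3)e_3$ and the unforced shear flow $u_1+iu_2=W(t,x_3)$, $u_3=0$. Then $\partial_tW+ibW/\varepsilon=\partial_3^2W$. Unless $b'W(0)\equiv0$, no norm $L^\infty(0,T;H^s)$ with $s>0$ stays bounded as $\varepsilon\to0$.

### Scope

Some hypothesis on the zeros of $B$ is necessary. The blow-up solution with smooth force due to OpenAI is compactly supported; see [LR, Corollary 1.3]. Rescaling it shows that Theorem 1 fails for $\nu=I$ whenever $B$ vanishes on an open set. We do not use this fact.

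By reflection, our results cover the nonlinear layer model of [DSR] on $\mathbb T^2\times(0,1)$ with free-slip walls, a body force, fixed aspect ratio and viscosities, and any smooth non-vanishing Coriolis factor. They also cover $B=(0,\cos x_2,\sin x_2)$ on the standard torus. We do not treat a vanishing factor such as $\beta x_2$, surface wind stress, or simultaneous thin-layer and inviscid limits. The threshold $\varepsilon_0$ is not explicit.

### Method

A wave of frequency $N$ travels a unit distance in time $\varepsilon N$. We prove Strichartz estimates on such intervals, following Burq, Gérard and Tzvetkov [BGT]. Summing them gives the *two-dimensional* Ladyzhenskaya inequality up to the frequency
$$N_*=\varepsilon^{-1/3}.$$
Above $N_*$, viscosity dominates the linear creation of small scales. The problem therefore reduces to excluding concentration at frequency $N_*$, although a fixed amount of energy may reach that frequency.

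For continuous spectrum we use the absence of atoms in the spectral measure. For point spectrum we compare the nonlinear solution with its own translates by return times of the linear flow.

The role of $H^1$ eigenfunctions is inspired by [CKRZ], the $L^3$ flux estimate by [CCFS], and the filtering in Theorem 2 by [S].

## 2. Notation and energy estimates

Assume $\varepsilon\le1/8$ and replace $f$ by $\mathbb Pf$. Implicit constants never depend on $\varepsilon$. Write $\|\cdot\|$ for the $L^2(\mathbb T)$ norm, and set
$$
\mathcal D=\partial_t+L/\varepsilon,\qquad \mathcal L=\mathcal D+A,\qquad S(t)=e^{-t(A+L/\varepsilon)} .
$$
The operators $S(t)$ are contractions on $H$. The operator $L$ is bounded on every Sobolev space.

Let $u_N=P_Nu$, for $N=1,2,4,\dots$, be a smooth Littlewood–Paley decomposition. For $N\ge2$ the multiplier $P_N$ is supported in $N/2\le|\xi|\le2N$. Put
$$
\theta_N=\min(1,\varepsilon N^3),\qquad w_N=\min\{\max(1,\varepsilon N^3),\,N\}.
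$$
Then $1\le w_{2N}/w_N\le8$, and $w_N=1$ for $N<N_*$. For $N\ge N_*$ we have $w_{2N}\ge2w_N$ and $w_N\ge N/N_*$.

Define the functions of time
$$
\tilde u_N=\sum_{N/8\le N'\le8N}\|u_{N'}\|+N^{-2}\|u\|,\qquad
G_N=\|P_N\mathcal Du\|+(\varepsilon N)^{-1}\tilde u_N .
$$
A smooth multiplier at scale $N$ commutes with multiplication by $B$ up to $O(1/N)$ in $L^2$. Frequencies of $u$ outside $[N/8,8N]$ contribute $O(N^{-\infty})\|u\|$ to $P_N(B\times u)$. Since $L$ is skew-adjoint, it follows that
$$
\|[P_N,L]u\|\lesssim N^{-1}\tilde u_N,\qquad \Big|\frac d{dt}\|u_N\|\Big|\le C_1G_N . \tag{2.1}
$$

On an interval $J=[t_0,t_1]$ of length at most $2$, let $\|\cdot\|_{p,q}$ be the $L^p_tL^q_x$ norm. For $H$-valued $u$, set
$$
\begin{aligned}
E(u)&=\|u\|_{\infty,2}+\|u\|_{L^2H^1}, & d(u)&=\|\mathcal Du\|_{L^2H^{-1}},\qquad Y=E+d,\\
e_N(u)&=\|u_N\|_{\infty,2}+N\|u_N\|_{2,2}, & X(u)&=E(u)+\sup_{N\ge N_*}w_N^{3/8}e_N(u),
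\end{aligned}
$$
$$
\gamma_N(u)=N\|\tilde u_N\|_{L^2(J)}+\theta_NN^{-1}\|P_N\mathcal Du\|_{2,2}+\theta_N^{1/2}\|u_N\|_{\infty,2}.
$$
For $R\ge1$ and dyadic $K\le RN_*$,
$$
\gamma_N\lesssim E+\theta_Nd,\qquad \sum_{N\le K}\gamma_N^2\lesssim_R(E+\theta_Kd)^2. \tag{2.2}
$$

If $\mathcal Lu=F$, the energy identity gives
$$
Y(u)\lesssim\|u(t_0)\|+\|F\|_{L^2H^{-1}}. \tag{2.3}
$$
In the energy identity for $u_N$, the Coriolis term contributes $O((\varepsilon N^3)^{-1}E\,e_N)$, by (2.1). Hence
$$
e_N(u)^2\lesssim\|u_N(t_0)\|^2+w_N^{-2}E(u)^2+\int_J|\langle F_N,u_N\rangle|\qquad(N\ge N_*). \tag{2.4}
$$

## 3. A two-dimensional inequality in three dimensions

Let $\omega(x,\xi)=B(x)\cdot\xi/|\xi|$ and
$$\mathcal G=\{(x,\xi):\ 1/8<|\xi|<8,\ \ 0<|\omega(x,\xi)|<|B(x)|\}.$$
Fix $\chi_1\in C_c^\infty(\{1/8<|\xi|<8\})$ equal to $1$ on $1/2\le|\xi|\le2$. We write $h=1/N$ and use the standard semiclassical calculus of the operators $\operatorname{Op}(m)=m(x,hD)$; see [Z].

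**Lemma 3.1.** *Let $|I|\le\varepsilon N$ and $\mathcal A_I=\inf_I\|u_N\|+\int_IG_N$. For $(p,q)=(4,4)$ or $(3,6)$, and for $m\in C_c^\infty(\mathcal G)$,*
$$
\|u_N\|_{L^p(I;L^q)}\lesssim(\varepsilon N^3)^{1/p}\mathcal A_I,\qquad
\|\operatorname{Op}(m)u_N\|_{L^{10/3}(I\times\mathbb T)}\lesssim_m(\varepsilon N^2)^{3/10}\mathcal A_I .
$$

*Proof.* For bounded $N$ this follows from Bernstein's inequality and (2.1). Let $N$ be large.

*Scalar reduction.* Let $\pi_\pm(\xi)$ be the orthogonal projections of $\mathbb C^3$ onto the eigenspaces of $(\xi/|\xi|)\times\cdot$ with eigenvalues $\pm i$. For $v\perp\xi$ we have $v=\pi_+v+\pi_-v$ and
$$\pi_\pm(B\times v)=\pm i\omega\,\pi_\pm v.$$
Take a real $\chi_2\in C_c^\infty(\mathbb R^3\setminus0)$ equal to $1$ on $1/16\le|\xi|\le16$. Let $\Omega$ be the self-adjoint part of the scalar operator $\operatorname{Op}(\chi_2\omega)$. As in (2.1),
$$
\|\pi_\pm P_NLu\mp i\Omega\,\pi_\pm P_Nu\|\lesssim N^{-1}\tilde u_N. \tag{3.1}
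$$
Thus $\|(\partial_t\pm i\Omega/\varepsilon)\pi_\pm u_N\|\lesssim G_N$.

*Curvature.* The following computation is known from constant rotation [KLT]. Let $|\xi|=1$, and let $\vartheta$ be the angle between $\xi$ and $B(x)$. In the spherical frame with pole $B(x)$,
$$
\partial_\xi^2\omega=|B(x)|\begin{pmatrix}0&\sin\vartheta&0\\ \sin\vartheta&-\cos\vartheta&0\\0&0&-\cos\vartheta\end{pmatrix}.
$$
Since $B$ has no zeros, this matrix always has rank at least $2$. It has rank $3$ on $\mathcal G$.

*Dispersion.* Let $m$ be supported in $1/8<|\xi|<8$, and suppose the rank is at least $k$ on its support. By a partition of unity, we may assume that the support is small.

We use the standard short-time parametrix [Z, Chapter 10]. For $|s|\le s_0$, the kernel of $e^{\mp is\Omega/h}\operatorname{Op}(m)^*$ is, up to $O(h^\infty)$,
$$
h^{-3}\int e^{i[(x-y)\cdot\xi-s\Psi(s,x,\xi)]/h}\,b(s,x,y,\xi;h)\,d\xi .
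$$
Here $\Psi$ is smooth, $\Psi|_{s=0}=\pm\omega$, and $b$ is uniformly smooth and supported near $\operatorname{supp}m$ in $(x,\xi)$.

For small $s_0$, the Hessian of $\Psi$ is invertible in $k$ suitable linear coordinates on this support. Stationary phase in those coordinates is uniform in the linear part of the phase. Since $\operatorname{Op}(m)$ is uniformly bounded on $L^\infty$, we obtain
$$
\|\operatorname{Op}(m)e^{\mp is\Omega/h}\operatorname{Op}(m)^*\|_{L^1\to L^\infty}\lesssim h^{-3}(h/|s|)^{k/2}.
$$
Interpolate with the $L^2$ bound, and apply $TT^*$ and the Hardy–Littlewood–Sobolev inequality on finitely many intervals. For $p>2$ and $\frac1p=\frac k2(\frac12-\frac1q)$, this gives
$$
\|\operatorname{Op}(m)e^{\mp is\Omega/h}\varphi\|_{L^p([-1,1];L^q)}\lesssim N^{(6/k-1)/p}\|\varphi\|.
$$
In the variable $t=\varepsilon Ns$ the constant becomes $(\varepsilon N^{6/k})^{1/p}$. Duhamel's formula gives the first estimate with $k=2$, $m=\chi_1$, and the second with $k=3$. ∎

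**Lemma 3.2.** *Let $u,v$ have finite $Y$ norms on $J$.*

*(a) For every $N$, and $(p,q)=(4,4)$ or $(3,6)$,*
$$\|u_N\|_{p,q}^p\lesssim w_N\|u_N\|_{\infty,2}^{p-2}\,e_N(u)\,\gamma_N(u).$$

*(b) For $m\in C_c^\infty(\mathcal G)$ and $N\le RN_*$,*
$$\|\operatorname{Op}(m)u_N\|_{10/3,10/3}\lesssim_{m,R}N^{-3/10}\,Y(u).$$

*(c) For $N'\le N\le RN_*$,*
$$\|u_{N'}\otimes v_N\|_{2,2}\lesssim_R(N'/N)^{1/2}\big(\|u\|_{\infty,2}+\theta_{N'}^{1/2}d(u)\big)\gamma_N(v).$$

*Proof.* Put $n(t)=\|u_N(t)\|+\eta$ with $\eta>0$. Partition $J$ as follows. An interval starting at $s_j$ ends when its length reaches $\varepsilon N$, when $C_1\int G_N$ reaches $n(s_j)/2$, or when $J$ ends.

There are finitely many intervals, and $n\simeq n(s_j)$ on each of them. On each interval except the last,
$$n(s_j)^p\lesssim\int n^{p-1}\big(G_N+n/(\varepsilon N)\big).$$
Sum Lemma 3.1, let $\eta\to0$, and use $\|u_N\|\le\varepsilon NG_N$. This gives
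$$
\|u_N\|_{p,q}^p\lesssim\varepsilon N^3\Big(\|u_N\|_{\infty,2}^p+\int_J\|u_N\|^{p-1}G_N\Big).
$$
By definition,
$$
\varepsilon N^2\|G_N\|_{L^2(J)}\le\max(1,\varepsilon N^3)\,\gamma_N. \tag{3.2}
$$
This proves (a) with $\max(1,\varepsilon N^3)$ in place of $w_N$. Bernstein's inequality $\|u_N\|_{L^q}\lesssim N^{3/p}\|u_N\|$ proves it with $N$ in place of $w_N$. Hence (a) holds.

The same summation, applied to the second estimate of Lemma 3.1, proves (b).

For (c), cut $J$ into intervals $I$ of length $\varepsilon N$ and at most one shorter interval. On the full intervals, $\mathcal A_I\le2\int_IG_N$. Lemma 3.1, Cauchy–Schwarz and (3.2), all applied to $v$, give
$$
\sum_I\|v_N\|_{L^4(I\times\mathbb T)}^2\lesssim_R(\varepsilon N^3)^{-1/2}\gamma_N(v)^2 .
$$
Each $I$ is a union of at most $N/N'$ intervals of length at most $\varepsilon N'$. Therefore
$$
\|u_{N'}\|_{L^4(I\times\mathbb T)}^2\lesssim_R(\varepsilon NN'^2)^{1/2}\big(\|u\|_{\infty,2}+\theta_{N'}^{1/2}d(u)\big)^2 .
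$$
Hölder's inequality on each $I$ proves (c). ∎

By (c) and the square function inequality, for $K\le RN_*$,
$$
\|P_{\le K}u\|_{4,4}^4+\sum_{N\le K}\|u_N\|_{4,4}^4\lesssim_R\big(\|u\|_{\infty,2}+\theta_K^{1/2}d(u)\big)^2\sum_{N\le K}\gamma_N(u)^2. \tag{3.3}
$$

**Proposition 3.3.** $\ \|u\|_{4,4}\lesssim X(u)^{3/4}\,Y(u)^{1/4}$.

*Proof.* Assume $u\ne0$. By (3.3) and (2.2), the sum of the blocks $N<N_*$ with $\theta_N\le(E/Y)^2$ has norm $O(E)$.

There are $O(1+\log(Y/E))$ other blocks with $N<N_*$. By Lemma 3.2(a), each has norm $O(E+E^{3/4}(\theta_NY)^{1/4})$. Their sum is $O(E^{3/4}Y^{1/4})$.

For $N\ge N_*$ the same lemma gives $\|u_N\|_{4,4}^4\lesssim w_N^{-1/8}X^3Y$. The fourth roots sum geometrically. ∎

We measure concentration with the seminorms
$$
[u]_R=\Big(\sum_{N\le RN_*}N\|u_N\|_{3,3}^3\Big)^{1/3}.
$$
Hölder's inequality and (3.3) give
$$
\|g\|_{3,3}^3\le\|g\|_{2,2}\|g\|_{4,4}^2,\qquad [u]_R^3\lesssim_R\|u\|_{L^2H^1}Y(u)^2. \tag{3.4}
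$$

**Lemma 3.4.** *Let $\varepsilon\to0$, and let $a,r,\zeta$ have bounded $Y$ norms on intervals $J$ that may depend on $\varepsilon$. Suppose that $\|a_N\|_{4,4}+\|r_N\|_{4,4}\lesssim w_N^{-1/2}$ for $N\ge N_*$, and that $[r]_R\to0$ for every $R$. Then $\int_J\int_{\mathbb T}a_ir_j\partial_k\zeta_l\to0$ for all indices.*

*Proof.* By (3.3) and the hypothesis, $a$ and $r$ are bounded in $L^4_{t,x}$. Removing their blocks with $N>RN_*$ changes the integral by $O(R^{-1/2})$.

Decompose the remaining integral dyadically, and order the three frequencies as $N_1\le N_2\le N_3$. Only terms with $N_2\simeq N_3\lesssim RN_*$ occur. Put $\gamma_N=\gamma_N(a)+\gamma_N(r)+\gamma_N(\zeta)$.

Applying Lemma 3.2(c) to the two lowest frequencies bounds each term by $C_R(N_1/N_2)^{1/2}\gamma_{N_2}\gamma_{N_3}$. By (2.2), the terms with $N_1\le N_2/\Lambda$ sum to $O_R(\Lambda^{-1/2})$.

By Hölder's inequality, the other terms sum to at most $C_\Lambda[a]_{CR}[r]_{CR}[\zeta]_{CR}$, which tends to zero. Now let $\Lambda\to\infty$ and then $R\to\infty$. ∎

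## 4. The linear flow does not concentrate

In this section $J=[0,2]$, and limits are taken as $\varepsilon\to0$.

**Lemma 4.1.** *If $\varphi\in H_c$ is fixed and $z(t)=S(t)\varphi$, then $[z]_R\to0$ for every $R$.*

*Proof. Step 1: $\|z\|_{2,2}\to0$.* We have $S(\varepsilon s)\to U(s)$ strongly, uniformly for bounded $s\ge0$. For smooth data this follows from Duhamel's formula, and the general case follows by density. Thus $z(t+\varepsilon s)=S(t)U(s)\varphi+o(1)$, uniformly in $t$.

Consider the average over $s\in[0,\sigma]$ of the rank-one operators $\langle\cdot,U(s)\varphi\rangle U(s)\varphi$. Bounding its norm by its Hilbert–Schmidt norm gives
$$
\sup_{\|g\|\le1}\frac1\sigma\int_0^\sigma|\langle U(s)\varphi,g\rangle|^2ds\le\Big(\frac1{\sigma^2}\int_0^\sigma\!\!\int_0^\sigma|\langle U(s-s')\varphi,\varphi\rangle|^2\,ds\,ds'\Big)^{1/2}. \tag{4.1}
$$
The right side tends to zero as $\sigma\to\infty$, by Wiener's theorem.

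Take $g=S(t)^*g_0$ and integrate in $t$. Letting $\varepsilon\to0$ and then $\sigma\to\infty$ shows that $\int_0^2|\langle z,g_0\rangle|^2\to0$ for each $g_0$. Since $z$ is bounded in $L^2H^1$, the claim follows.

*Step 2: functional calculus.* Let $\psi\in C_c^\infty(\mathbb R)$ be even, and write $\psi(iL)=(2\pi)^{-1}\int\hat\psi(s)U(s)\,ds$.

The iterated commutators of $L$ with spatial derivatives are bounded on $H$. Those of $U(s)$ therefore grow at most polynomially in $s$. It follows that $[A,\psi(iL)]$ is bounded from $L^2$ to $H^{-1}$. By (2.3) and Step 1,
$$
Y(\psi(iL)z)\le C\|\psi(iL)\varphi\|+o(1), \tag{4.2}
$$
with $C$ independent of $\psi$.

For $N\ge2$, put $W_\pm(s)=\operatorname{Op}(\chi_1e^{\mp is\omega})\pi_\pm P_N$. By (3.1) and the symbolic calculus, $W_\pm'+W_\pm L=O(h(1+|s|)^k)$ in operator norm, for some $k$. Differentiating $W_\pm(s')U(s-s')$ in $s'$ gives
$$\pi_\pm P_NU(s)=W_\pm(s)+O(h(1+|s|)^{k+1}).$$
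Integrate against $\hat\psi$ and sum over the two signs to obtain
$$
P_N\psi(iL)=\operatorname{Op}(\chi_1\psi(\omega))P_N+O_\psi(1/N). \tag{4.3}
$$

*Step 3: the degenerate directions.* Let $0<\delta<\min|B|/10$. Choose a finite smooth partition of unity $\rho_j\ge0$ on the range of $|B|$, with $\rho_j$ supported in $[(j-1)\delta,(j+1)\delta]$. Only indices $j>9$ are needed.

For these $j$ and for $j=0$, choose even cutoffs $0\le\psi_j\le1$. We require that $\psi_j(\lambda)=1$ when $||\lambda|-j\delta|\le3\delta$, and that $\psi_j(\lambda)=0$ when $||\lambda|-j\delta|\ge4\delta$. The symbol
$$
m=\chi_1(\xi)\Big(1-\psi_0(\omega)-\sum_{j>0}\rho_j(|B(x)|)\psi_j(\omega)\Big)
$$
vanishes where $|\omega|\le\delta$ and where $|\omega|\ge|B|-\delta$. Hence $m\in C_c^\infty(\mathcal G)$.

Put $z^j=\psi_j(iL)z$. By (4.3),
$$
z_N=\chi_1(hD)\big[\operatorname{Op}(m)z_N+g_N+O_{L^2}(C_\delta/N)\big],\qquad g_N=P_Nz^0+\sum_{j>0}\rho_j(|B|)P_Nz^j .
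$$
The operator $\chi_1(hD)$ is uniformly bounded on $L^3$. By Bernstein's inequality, the error contributes $O_\delta(N^{-1/2})$ to $N\|z_N\|_{3,3}^3$. For $N\le RN_*$, Lemma 3.2(b) gives
$$
N\|\operatorname{Op}(m)z_N\|_{3,3}^3\le N\|\operatorname{Op}(m)z_N\|_{2,2}^{1/2}\|\operatorname{Op}(m)z_N\|_{10/3,10/3}^{5/2}\lesssim_{\delta,R}N^{-1/4}.
$$

The spectral measure of $\varphi$ has no atoms, so $\kappa(\delta)=\max_j\|\psi_j(iL)\varphi\|$ tends to zero with $\delta$. The $\psi_j$ have bounded overlap. Convexity, (3.3) and (4.2) therefore give
$$
\sum_NN^2\|g_N\|_{2,2}^2\lesssim\sum_jY(z^j)^2\lesssim\|\varphi\|^2+o(1),
$$
$$
\sum_{N\le RN_*}\|g_N\|_{4,4}^4\lesssim_R\sum_jY(z^j)^4\lesssim\kappa(\delta)^2\|\varphi\|^2+o(1).
$$
The implicit constants here are independent of $\delta$.

By Step 1, the blocks $N\le N_0$ contribute $o(1)$ to $[z]_R^3$ for each fixed $N_0$. Using (3.4) and Cauchy–Schwarz for $g_N$, we conclude that
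$$\limsup\,[z]_R^3\le C_{\delta,R,\varphi}N_0^{-1/4}+C_R\,\kappa(\delta)\|\varphi\|^2 .$$
Let $N_0\to\infty$ and then $\delta\to0$. ∎

Eigenfunctions of $L$ are not assumed to be smooth. The next lemma uses only that they lie in $L^2$.

**Lemma 4.2.** *There are measurable sets $\mathcal T_\varepsilon\subset[0,1]$ with $\sup\mathcal T_\varepsilon\to0$ and $N_*^2|\mathcal T_\varepsilon|\to\infty$, such that for every $\varphi\in H_p$,*
$$\sup_{\tau\in\mathcal T_\varepsilon}\|S(\tau)\varphi-\varphi\|\to0 .$$

*Proof.* Let $L\varphi=i\lambda\varphi$, and take $N\in[N_*,2N_*)$. The operators $N[L,P_{\le N}]$ and $N^{-2}AP_{\le N}$ are uniformly bounded and tend to zero on smooth fields. Hence they tend to zero strongly, and
$$
\|\mathcal L(e^{-i\lambda t/\varepsilon}P_{\le N}\varphi)\|=o\big((\varepsilon N)^{-1}+N^2\big)=o(N_*^2).
$$
By Duhamel's formula, for every fixed $\Lambda$,
$$
\sup_{0\le t\le\Lambda N_*^{-2}}\|S(t)\varphi-e^{-i\lambda t/\varepsilon}\varphi\|\to0. \tag{4.4}
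$$

Let $\varphi_j$ be an orthonormal eigenbasis of $H_p$, with eigenvalues $i\lambda_j$. Put
$$\mathcal R_k=\{s\ge0:\ |e^{i\lambda_js}-1|\le1/k\ \text{ for all } j\le k\}.$$
There is $c_k>0$ such that $|\mathcal R_k\cap[0,\sigma]|\ge c_k\sigma$ for all $\sigma$. To see this, partition the $k$-torus into finitely many small cells. One cell contains $(e^{i\lambda_js})_{j\le k}$ for a fixed proportion of the times $s\in[0,\sigma]$. Subtract from these times one of them that is close to their infimum.

The set $\varepsilon\mathcal R_k\cap[0,kc_k^{-1}N_*^{-2}]$ thus has measure at least $kN_*^{-2}$. By (4.4), on this set $\|S(\tau)\varphi_j-\varphi_j\|\le2/k$ for $j\le k$, once $\varepsilon$ is small. Let $k=k(\varepsilon)\to\infty$ slowly enough, and conclude by density. ∎

From now on, solutions are extended by zero to $t<0$. We write $z^\tau(t)=z(t-\tau)$.

**Lemma 4.3.** *Let $\mathcal Lz=f$ and $z(0)=u_0$. The data may depend on $\varepsilon$, with $\|u_0\|_{H^1}+\|f\|_{2,2}$ bounded. Then for every $R$,*
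$$
\sup_{\tau\in\mathcal T_\varepsilon}[z-z^\tau]_R+\max_{N_*\le N\le RN_*}N^{1/3}\|z_N\|_{3,3}\to0. \tag{4.5}
$$

*Proof.* The left side is a seminorm bounded by $C_RY(z)$. It does not increase when $z$ is delayed in time.

First let $z=S(t)\varphi$ with $\varphi\in H$ fixed. For $\varphi\in H_c$, apply Lemma 4.1. Now let $\varphi\in H_p$ and $\tau\in\mathcal T_\varepsilon$.

On $[\tau,2]$, the difference $z-z^\tau=S(t-\tau)(S(\tau)\varphi-\varphi)$ tends to zero in $Y$. On $[0,\tau]$, the energy identity gives $\|z\|_{L^2H^1}\to0$, because $\|S(\tau)\varphi\|\to\|\varphi\|$ and $\tau\to0$. By (3.4), the first term of (4.5) tends to zero.

For $N\ge N_*$, uniformly in $t$,
$$
\|z_N(t)\|\le\inf_{\tau\in\mathcal T_\varepsilon}\|z_N(t+\tau)\|+o(1)\le C(N^2|\mathcal T_\varepsilon|)^{-1/2}+o(1)=o(1).
$$
Lemma 3.2(a) and (3.4) now show that the second term tends to zero.

This convergence is uniform on bounded subsets of any finite-dimensional space of data $\varphi$. Duhamel's formula and Minkowski's inequality therefore prove (4.5) for the data $P_{\le N_0}u_0$ and $P_{\le N_0}f$. By (2.3), the remainder contributes $O_R(1/N_0)$. Let $N_0\to\infty$. ∎

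## 5. Proof of Theorem 1

For fixed $\varepsilon$, the Coriolis term is a bounded linear perturbation. The classical theory gives a unique maximal strong solution. By the usual $H^1$ estimate, it continues as long as its $L^\infty_tL^4_x$ norm is finite.

**Proposition 5.1.** *Let $\|u_0\|_{H^1}+\|f\|_{L^2(0,2;L^2)}\le M$. If $\varepsilon\le\varepsilon_1(M)$, the strong solution exists on $[0,2]$ and satisfies $\|u\|_{4,4}\le C(M)$.*

*Proof.* For a given $N$, write
$$u^\flat=\sum_{N'\le N/16}u_{N'},\qquad u^\sharp=u-u^\flat.$$
Let $k_N$ be the convolution kernel of $P_N$ on $\mathbb R^3$. For divergence-free $a$,
$$[P_N,a\cdot\nabla]v(x)=\int\nabla k_N(y)\cdot\big(a(x-y)-a(x)\big)\,v(x-y)\,dy .$$
Since $\langle a\cdot\nabla v_N,v_N\rangle=0$, we obtain, whenever $\sum1/q_i=1$,
$$
|\langle P_N(a\cdot\nabla v),v_N\rangle|\lesssim\|\nabla a\|_{L^{q_1}}\|v\|_{L^{q_2}}\|v_N\|_{L^{q_3}}. \tag{5.1}
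$$

Work on $J=[0,T]$, with $T\le2$ less than the lifespan. For $N\ge N_*$, put $\Phi_N=\int_J|\langle P_N(u\cdot\nabla u),u_N\rangle|$. We have
$$P_N(u\cdot\nabla u)=P_N\big(u^\flat\cdot\nabla u^\sharp+u^\sharp\cdot\nabla u^\flat+\operatorname{div}(u^\sharp\otimes u^\sharp)\big).$$
Apply (5.1) to the first term and Hölder's inequality to the others. This gives two bounds:
$$
\Phi_N\lesssim\big(N^{-1}\|\nabla u^\flat\|_{3,6}\|u^\sharp\|_{6,3}+\|u^\sharp\|_{4,4}^2\big)\,e_N(u), \tag{5.2}
$$
$$
\Phi_N\lesssim\big(\|\nabla u^\flat\|_{3,3}+N\|u^\sharp\|_{3,3}\big)\|u^\sharp\|_{3,3}\|u_N\|_{3,3}. \tag{5.3}
$$
The energy identity gives $E(u)\lesssim M$. By (2.4) and $w_N\le N$,
$$
e_N(u)\le C_0\big(Mw_N^{-1}+\Phi_N^{1/2}\big)\qquad(N\ge N_*), \tag{5.4}
$$
where $C_0$ depends only on $B,\nu,\mathbb T$. Define
$$
Z(T)=\sup_{N\ge N_*}w_N^{9/10}e_N(u),\qquad K=C_0M+1 .
$$
For fixed $\varepsilon$, a strong solution has $e_N=O(1/N)$ on compact intervals of existence. Hence $Z$ is continuous. Also $Z(0)<K$.

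It suffices to show that $Z$ never reaches $K$ when $\varepsilon$ is small. Indeed, $w_N=N$ for $N\ge\varepsilon^{-1/2}$. So the bound $Z\le K$ controls $u$ in $L^\infty_tL^4_x$ by Bernstein's inequality, and the solution continues.

Assume from now on that $Z(T)\le K$. Implicit constants may depend on $M$.

**Step 1: consequences of $Z\le K$.** We have $X(u)\lesssim1$, and $e_N(u)\lesssim w_N^{-9/10}$ for all $N$. By the equation and Proposition 3.3,
$$Y(u)\lesssim1+\|u\|_{4,4}^2\lesssim1+Y(u)^{1/2}.$$
Therefore
$$
Y(u)+\|u\|_{4,4}\lesssim1. \tag{5.5}
$$

Lemma 3.2(a) gives $\|u_N\|_{3,6}\lesssim w_N^{-4/15}$. Summing with the help of $w_N/w_{N'}\le(N/N')^3$ for $N'\le N$, we find
$$
N^{-1}\|\nabla u^\flat\|_{3,6}\lesssim w_N^{-4/15}. \tag{5.6}
$$

Let $\Gamma=\sup_Nw_N^{17/30}\|u_N\|_{4,4}$. This is finite for a strong solution, since $\|u_N\|_{4,4}\lesssim N^{1/4}e_N$. For $N\ge N_*$, the equation and (5.5) give
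$$\gamma_N(u)\lesssim w_N^{-9/10}+\|u^\sharp\|_{4,4}\lesssim(1+\Gamma)w_N^{-17/30}.$$
By Lemma 3.2(a),
$$\|u_N\|_{4,4}^4\lesssim(1+\Gamma)\,w_N^{1-27/10-17/30}=(1+\Gamma)\,w_N^{-68/30}.$$
Together with (5.5) for $N<N_*$, this yields $\Gamma^4\lesssim1+\Gamma$. Now use the interpolation inequality $\|g\|_{6,3}\le\|g\|_{4,4}^{2/3}\|g\|_{\infty,2}^{1/3}$. For $N\ge N_*$ we obtain
$$
\|u^\sharp\|_{4,4}\lesssim w_N^{-17/30},\qquad\|u^\sharp\|_{6,3}\lesssim w_N^{-61/90}. \tag{5.7}
$$

**Step 2: reduction to $N\simeq N_*$.** Insert (5.6) and (5.7) into (5.2) and (5.4). This gives $e_N(u)\lesssim w_N^{-17/18}$. Since $17/18>9/10$, there is $R=R(M)\ge2$ such that
$$
w_N^{9/10}e_N(u)\le1/2\qquad(N>RN_*). \tag{5.8}
$$

Suppose, for a contradiction, that along a sequence $\varepsilon\to0$ there are admissible data and times $T\le2$ with $Z(T)=K$. We shall prove that
$$
\max_{N_*\le N\le RN_*}N^{1/3}\|u_N\|_{3,3}\to0. \tag{5.9}
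$$
This suffices. By (3.4) and (5.5), $\|u_{N'}\|_{3,3}\lesssim N'^{-1/3}$ for every $N'$. Then (5.3) and (5.9) give $\Phi_N\to0$ for $N_*\le N\le RN_*$. By (5.4) and (5.8), $Z(T)\le\max(1/2,C_0M+o(1))<K$, which is the desired contradiction.

**Step 3: comparison with a time translate.** Let $z$ be the linear solution of Lemma 4.3, and put $y=u-z$. By (2.3), (2.4), Lemma 3.2(a) and Proposition 3.3,
$$
Y(z)+\|z\|_{4,4}\lesssim1,\qquad e_N(z)\lesssim w_N^{-1},\qquad\|z_N\|_{4,4}\lesssim w_N^{-1/2}.
$$
Choose any $\tau=\tau(\varepsilon)\in\mathcal T_\varepsilon$, and set
$$r=z-z^\tau,\qquad\mathcal Nv=\mathbb P(u\cdot\nabla v+v\cdot\nabla u^\tau).$$
Since $y(0)=0$, the extension of $y$ by zero is continuous. Therefore $\mathcal L(y-y^\tau)=-\mathcal N(y-y^\tau+r)$ on $[0,T]$. Split $y-y^\tau=\zeta+D$, where
$$
\mathcal L\zeta=-\mathcal Nr,\qquad\mathcal LD=-\mathcal ND-\mathcal N\zeta,\qquad\zeta(0)=D(0)=0 .
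$$

The $L^4$ bounds and (2.3) give $Y(\zeta)\lesssim1$. For $N\ge N_*$, each product contributing to $P_N\mathcal Nr$ has a $\sharp$ factor. Hence $N^{-1}\|P_N\mathcal Nr\|_{2,2}\lesssim w_N^{-1/2}$, and (2.4) gives $e_N(\zeta)\lesssim w_N^{-1/2}$. Since $D=y-y^\tau-\zeta$, we have
$$
e_N(\zeta)+e_N(D)\lesssim w_N^{-1/2}\qquad(N\ge N_*). \tag{5.10}
$$

The energy identity for $\zeta$ reads
$$
\tfrac12\|\zeta(t)\|^2+\int_0^t\langle A\zeta,\zeta\rangle=\sum_{i,j}\int_0^t\!\!\int_{\mathbb T}(u_jr_i+r_ju_i^\tau)\,\partial_j\zeta_i .
$$
By Lemma 4.3, $[r]_{R'}\to0$ for every $R'$. Apply Lemma 3.4 separately to the parts of $[0,t]$ before and after $\tau$. It shows that the right side tends to zero for every choice of $t=t(\varepsilon)\le T$.

Thus $E(\zeta)\to0$, and (5.10) gives $X(\zeta)\to0$. By Proposition 3.3, $\|\zeta\|_{4,4}\to0$. Consequently
$$\mu:=\|\mathcal N\zeta\|_{L^2(0,T;H^{-1})}\to0 .$$

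**Step 4: $D$ tends to zero.** With norms taken over a subinterval $I$, define
$$
\mathcal C_I(a)=\|a\|_{4,4}+\sum_{N\ge N_*}\big(w_N^{3/8}\|a^\sharp\|_{4,4}+w_N^{1/4}N^{-1}\|\nabla a^\flat\|_{3,6}\big).
$$
By (5.5)–(5.7), $\mathcal C_I(u)+\mathcal C_I(u^\tau)$ is bounded for $I=[0,T]$. This quantity is a sum of $L^p(I)$ norms with $p\le4$. It is therefore continuous in the endpoints, and its fourth power is superadditive in $I$ by Minkowski's inequality. For a small fixed $\eta$, we can thus cut $[0,T]$ into $O(\eta^{-4})$ intervals on which it is at most $\eta$.

On one such interval $I=[t_0,t_1]$, write $X=X(D)$ and $Q=\|D\|_{4,4}$. Both are finite. By the equation, $Y(D)\lesssim X+\eta Q+\mu$. For small $\eta$, Proposition 3.3 and (2.3) then give
$$
Q\lesssim X+\mu,\qquad E(D)\lesssim\|D(t_0)\|+\eta X+\mu. \tag{5.11}
$$

For $N\ge N_*$,
$$
P_N\mathcal ND=\mathbb PP_N\big(u^\flat\cdot\nabla D^\sharp+D^\sharp\cdot\nabla(u^\tau)^\flat+u^\sharp\cdot\nabla D+D\cdot\nabla(u^\tau)^\sharp\big).
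$$
Use (5.1) on the first term, and write the last two in divergence form. Since $\|D^\sharp\|_{6,3}\lesssim Q^{2/3}(w_N^{-3/8}X)^{1/3}$, we get
$$
\begin{aligned}
\int_I|\langle P_N\mathcal ND,D_N\rangle|&\lesssim\eta\big(w_N^{-1/4}\|D^\sharp\|_{6,3}+w_N^{-3/8}Q\big)e_N(D)\\
&\lesssim\eta\,w_N^{-3/8}(X+\mu)\,e_N(D).
\end{aligned}
$$
By (2.4),
$$
e_N(D)\lesssim\|D_N(t_0)\|+w_N^{-1}E(D)+\eta\,w_N^{-3/8}(X+\mu)+\mu .
$$
In view of (5.10), the last term can be replaced by $\min(\mu,w_N^{-1/2})\le\mu^{1/4}w_N^{-3/8}$. Combining this with (5.11) gives
$$
X\lesssim\|D(t_0)\|+\sup_{N\ge N_*}w_N^{3/8}\|D_N(t_0)\|+\eta X+\mu^{1/4}.
$$
Fix $\eta$ small enough to absorb $\eta X$, and iterate over the boundedly many intervals. We obtain $\|D\|_{L^\infty(0,T;L^2)}\lesssim\mu^{1/4}\to0$.

**Step 5: conclusion.** The choice of $\tau(\varepsilon)$ was arbitrary. Steps 3 and 4 therefore show that
$$\sup_{\tau\in\mathcal T_\varepsilon}\|y-y^\tau\|_{\infty,2}\to0.$$
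For $N\ge N_*$ and $t\le T$, it follows that
$$
\|y_N(t)\|\le\inf_{\tau\in\mathcal T_\varepsilon}\|y_N(t-\tau)\|+o(1)\le|\mathcal T_\varepsilon|^{-1/2}\|y_N\|_{2,2}+o(1).
$$
The right side tends to zero, because $\|y_N\|_{2,2}\lesssim1/N_*$ and $N_*^2|\mathcal T_\varepsilon|\to\infty$. Lemma 3.2(a) and (3.4) now give (5.9) with $y$ in place of $u$. Lemma 4.3 gives it for $z$, so (5.9) holds.

Hence $Z$ never reaches $K$, and (5.5) supplies the $L^4$ bound. ∎

### Iteration

It remains to bound the energy for all time. This needs a short argument, because $L$ may exchange energy with the spatial mean, on which $A$ vanishes.

Let $H_0$ be the largest $L$-invariant space of constant fields. The force, the viscous term and the convective term have zero mean. So the projection of $u$ onto $H_0$ has constant norm. Let $v$ be the projection of $u$ onto $H_0^\perp$. By the energy identity and Poincaré's inequality,
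$$
\tfrac d{dt}\|v\|^2+c\|\nabla v\|^2\le C\|f\|^2. \tag{5.12}
$$

Let $\varphi^\circ$ denote the mean-free part of $\varphi$. For $\varphi\in H_0^\perp$,
$$
\|\varphi\|^2\lesssim\|\varphi^\circ\|^2+\int_0^1\|(U(s)\varphi)^\circ\|_{H^{-3}}^2\,ds. \tag{5.13}
$$
Indeed, by the definition of $H_0$, the integral is a positive definite form on the finite-dimensional space of constants in $H_0^\perp$. The general case follows from the triangle inequality.

Suppose the solution exists on $[k,k+1]$ with $\|u\|\le M'$ there. For $0\le s\le1$ and $t\in[k,k+1-\varepsilon]$, the equation gives
$$\|v(t+\varepsilon s)-U(s)v(t)\|_{H^{-3}}\le C(M,M')\,\varepsilon^{1/2}.$$
For $\varepsilon$ small in terms of $M$ and $M'$, (5.13) then yields
$$\int_k^{k+1}\|v\|^2\le C\int_k^{k+1}\|\nabla v\|^2+1,$$
with $C$ independent of $M$ and $M'$. By (5.12), we also have $\|v(k+1)\|^2\le\int_k^{k+1}\|v\|^2+CM^2$. Integrating (5.12) and using these two bounds gives
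$$
(1+c')\|v(k+1)\|^2\le\|v(k)\|^2+C'(M^2+1),
$$
with $c',C'>0$ independent of $M$ and $M'$.

Put $M_1^2=\max(M^2,C'(M^2+1)/c')$. We show by induction that, for small $\varepsilon$, the solution exists on $[0,k+1]$ and $\|v(k)\|\le M_1$. The case $k=0$ is Proposition 5.1.

Given the statement for $k$, (5.12) bounds $E(u)$ on $[k,k+1]$ in terms of $M$ alone. The preceding inequality then gives $\|v(k+1)\|\le M_1$. Moreover, there is $t_k\in[k,k+1]$ with $\|u(t_k)\|_{H^1}\le C(M)$. Proposition 5.1 extends the solution to time $t_k+2\ge k+2$, with a uniform $L^4$ bound on $[t_k,t_k+2]$.

None of the conditions on $\varepsilon$ depends on $k$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

**The forms and uniqueness.** Let $\varphi\in V_0$. Apply (3.3) and (2.2) to $U(t/\varepsilon)\varphi$ on $[0,1]$, for which $d=0$. Let $\varepsilon\to0$ and then $K\to\infty$. This gives the averaged Ladyzhenskaya inequality
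$$
\mathfrak M\|U(s)\varphi\|_{L^4}^4\lesssim\|\varphi\|^2\|\varphi\|_V^2 .
$$
Consequently
$$
|\mathfrak b(\varphi,\psi,g)|\lesssim\big(\|\varphi\|\,\|\varphi\|_V\big)^{1/2}\|\psi\|_V\big(\|g\|\,\|g\|_V\big)^{1/2}.
$$
Moreover, $\mathfrak b$ is antisymmetric in its last two arguments, and $\mathfrak a(\varphi,\varphi)+\|\varphi\|^2\simeq\|\varphi\|_V^2$. Both forms therefore extend to $V$.

A solution of (1.2) has $\partial_tv\in L^2_{loc}V'$. So the difference $w=v_1-v_2$ of two solutions can be used as a test function, which gives
$$\tfrac d{dt}\|w\|^2\lesssim(1+\|v_1\|_V^2)\|w\|^2.$$
Uniqueness follows from Gronwall's lemma, as in two dimensions.

**A compactness inequality.** Choose increasing finite-dimensional spaces $F_n$, spanned by $H^1$ eigenfunctions, whose union is $L^2$-dense in $V$. Write $\mathfrak M_n=n^{-1}\int_0^nds$. We claim that for every $\delta>0$ there is $n$ such that
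$$
\operatorname{dist}_{L^2}(\varphi,F_n)\le\delta\big(\mathfrak M_n\|g(s)\|_{H^1}^2\big)^{1/2}+n\big(\mathfrak M_n\|g(s)-U(s)\varphi\|^2\big)^{1/2} \tag{6.1}
$$
for all $\varphi\in H$ and all $g\in L^2(0,n;H\cap H^1)$.

If not, there are $\varphi_n,g_n$ for which the left side equals $1$ and the right side is less than $1$. Then $\varphi_n$ is bounded, and we may assume $\varphi_n\rightharpoonup\varphi$.

The operators $T_n=\mathfrak M_n\,U(s)^*(1-\Delta)^{-1}U(s)$ converge in norm to a compact operator $T$. This follows from the mean ergodic theorem in the Hilbert–Schmidt class, applied to finite-rank approximations of $(1-\Delta)^{-1}$. By (4.1), $T$ vanishes on $H_c$.

For any bounded sequence $\psi_n$ in $H$,
$$
|\langle\varphi_n,\psi_n\rangle|=|\mathfrak M_n\langle g_n(s),U(s)\psi_n\rangle|+o(1)\le\delta^{-1}\langle T_n\psi_n,\psi_n\rangle^{1/2}+o(1).
$$
Taking $\psi_n=\varphi_n-\varphi$ shows that $\varphi_n\to\varphi$ strongly. Taking $\psi_n$ to be a fixed element of $H_c$ shows that $\varphi\in H_p$.

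Next, $\mathfrak M_ne^{i\lambda s}g_n(s)\to\Pi_\lambda\varphi$ in $L^2$. Finitely many distinct exponentials are asymptotically orthonormal for $\mathfrak M_n$. Bessel's inequality therefore gives $\|\varphi\|_V\le1/\delta$. Hence $\operatorname{dist}(\varphi_n,F_n)\to0$, a contradiction. This proves (6.1).

**Compactness of the solutions.** Fix $T$. By Theorem 1, on $[0,T+1]$ the solution $u$ is bounded in $L^\infty L^2\cap L^2H^1$, and $\mathcal Du$ is bounded in $L^2H^{-1}$.

For bounded $s$, the difference $u(t+\varepsilon s)-U(s)u(t)$ is therefore $O(\varepsilon)$ in $L^2_tH^{-1}$ and bounded in $L^2_tH^1$. So it tends to zero in $L^2_{t,x}$. Apply (6.1) with $\varphi=u(t)$ and $g(s)=u(t+\varepsilon s)$. This gives
$$\limsup_{\varepsilon\to0}\|\operatorname{dist}(u,F_n)\|_{L^2(0,T)}\le C_T\,\delta.$$
The same bound holds for $v^\varepsilon=U(-t/\varepsilon)u$, because $F_n$ is invariant.

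For $g\in V_0$, the derivative $\frac d{dt}\langle v^\varepsilon,g\rangle=\langle\mathcal Du,U(t/\varepsilon)g\rangle$ is bounded in $L^2(0,T)$. Hence a subsequence of $v^\varepsilon$ converges in $L^2_{t,x}$ to some $v\in L^\infty(0,T;H_p)$. For each $g\in V_0$, $\langle v^\varepsilon,g\rangle$ converges uniformly in time.

**Identification of the limit.** By the Riemann–Lebesgue lemma,
$$
e^{i\lambda t/\varepsilon}u\rightharpoonup\Pi_\lambda v\quad\text{weakly in }L^2(0,T;H^1). \tag{6.2}
$$
For a finite symmetric set $\Lambda\subset\mathbb R$, put $v_\Lambda=\sum_{\lambda\in\Lambda}\Pi_\lambda v$. Both $\langle u,U(t/\varepsilon)v_\Lambda\rangle_{L^2H^1}$ and $\|U(t/\varepsilon)v_\Lambda\|_{L^2H^1}^2$ tend to $\|v_\Lambda\|_{L^2V}^2$. So $\|v_\Lambda\|_{L^2V}$ is bounded independently of $\Lambda$, and $v\in L^2(0,T;V)$.

Test (1.1) against $U(t/\varepsilon)g$, with $g\in V_0$. The linear terms converge to those of (1.2), by (6.2) and the Riemann–Lebesgue lemma.

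In the term $\int\langle u\cdot\nabla u,U(t/\varepsilon)g\rangle$, replace the first $u$ by $U(t/\varepsilon)v_\Lambda$. The test function is bounded in $L^\infty_tL^6_x$, and $\|\psi\|_{L^3}^2\lesssim\|\psi\|\,\|\psi\|_{H^1}$. So the upper limit of the error is $O(\|v-v_\Lambda\|_{2,2}^{1/2})$. By (6.2), the modified term converges to $\int\mathfrak b(v_\Lambda,v,g)$.

Letting $\Lambda$ exhaust the eigenfrequencies yields (1.2). By uniqueness, the whole family converges. Since $T$ was arbitrary, Theorem 2 follows. ∎
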